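\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Fqq}{\mathbb{F}_{q^2}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\mP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ov}{\overline}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}

\begin{document}

\title[Maximal function fields below the GK genus]{Maximal function fields below the Giulietti--Korchm\'aros genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Beelen, Montanucci and Niemann proved that in characteristic $3$ a maximal function field over $\Fqq$ with the third largest genus is unique. Ma and Wang then classified the maximal function fields down to the genus of the Giulietti--Korchm\'aros function field, which is about $q^{5/3}/2$. In this article the classification is continued below that genus. We show that, for an absolute constant $C$, every maximal function field over $\Fqq$ of genus at least $Cq^{13/8}$ is a Galois subfield of the Hermitian or of the Giulietti--Korchm\'aros function field.
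\end{abstract}

\maketitle

\section{Introduction}

Let $q$ be a power of a prime $p$. A function field of genus $g$ with full constant field $\Fqq$ has at most $q^2+1+2qg$ places of degree one, and it is called $\Fqq$-maximal when this number is reached. The basic example is the Hermitian function field
$$H_q=\Fqq(x,y),\qquad y^q+y=x^{q+1}.$$
Its Galois subfields, that is, the fixed fields of its groups of automorphisms, are maximal too. One would like to know to what extent they account for the maximal function fields of large genus.

The largest possible genus is $q(q-1)/2$ \cite{Ih}, and only $H_q$ attains it \cite{RS}. The second largest is $\lfloor (q-1)^2/4\rfloor$, again for a single function field \cite{FGT,AT,KT2}. The third largest is $\lfloor(q^2-q+4)/6\rfloor$ \cite{KT2}. Beelen, Montanucci and Niemann \cite{BMN} proved uniqueness for this genus when $q\geq 9$ is a power of $3$, by placing the curve on a cubic surface. The function fields in these three results are Galois subfields of $H_q$ of index $1$, $2$ and $3$. Further gaps in the spectrum of genera were found by Tafazolian \cite{Ta}.

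This pattern eventually breaks down. For $q=n^3$, the Giulietti--Korchm\'aros function field \cite{GK}
$$GK_n=\Fqq(x,y,z),\qquad y^n+y=x^{n+1},\quad z^{n^2-n+1}=x^{n^2}-x,$$
is maximal of genus
$$g_*(q)=\tfrac12\bigl(q^{5/3}-2q+q^{2/3}\bigr),$$
and it is not a subfield of $H_q$ if $n>2$. Ma and Wang \cite{MW} recently proved that it is the first exception. For $q\geq125$, every maximal function field of genus greater than $g_*(q)$ is a Galois subfield of $H_q$, and $GK_n$ is the only one of genus $g_*(q)$. They also extended the uniqueness theorem of \cite{BMN} to all $q\geq 27$.

We show that below $g_*(q)$ there is a long range in which nothing occurs beyond the Galois subfields of these two function fields.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that the following holds for every prime power $q$ and every $\Fqq$-maximal function field $F$ of genus $g$.
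\begin{enumerate}
\item[(i)] If $g\geq Cq^{13/8}$, then $F$ is isomorphic to a Galois subfield of $H_q$, or $q=n^3$ and $F$ is isomorphic to a Galois subfield of $GK_n$.
\item[(ii)] If $q\in\{p,p^2\}$ and $g\geq Cq^{8/5}$, then $F$ is isomorphic to a Galois subfield of $H_q$.
\end{enumerate}
\end{theorem}

Thus, whenever $q$ is not a cube, the exponent $5/3$ in the theorem of Ma and Wang drops to $13/8$. When $q=n^3$ is large, $GK_n$ is isolated: by the Hurwitz formula, any other maximal function field that is not a Galois subfield of $H_q$ has genus at most $(g_*(q)+1)/2$.

We have not computed $C$, so the theorem is a statement about large $q$. We also do not claim that $13/8$ is optimal. It cannot be replaced by an exponent below $3/2$: Skabelund's covers of the Suzuki curves \cite{Sk} have genus about $q^{3/2}/2$, exist for infinitely many non-cubes $q$, and are not Galois covered by the Hermitian curve \cite{GMQZ}. Whether (i) holds with exponent $3/2$ is left open.

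Several ingredients of the proof appear already in \cite{MW}, in the range considered there. These are the surface $S$ containing the curve, its special hyperplane sections and their tangent maps, the use of heights, the recovery of $H_q$ from a map $\mP^2\to S$ and a bilinear factor, and the use of the Gauss map to detect a cone. We add three things. First, a Hodge index estimate and a Schwarz lemma along the curve, of the kind used in algebraization theorems \cite{Bo}, give a criterion for a Hermitian cover that works down to genus $Cq^{3/2}$. Second, if the criterion fails, we find a threefold that is a quotient of $\mP^3$, by imitating the classical coordinatization of projective space. Third, we classify the space curves that result.

Section 2 contains the preliminaries and constructs $S$. In Section 3 we split the problem into two cases. Section 4 shows how to recognize quotients of projective space and uses this to treat the first case. The second case is treated in Section 5 for space curves and in Section 6 in general, where the proof of Theorem \ref{thm:main} is completed.

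\section{Preliminaries}

We use the language of curves and work over $k=\ov{\F}_q$. For $x,y\in\mP^r$ put $\langle x,y\rangle=\sum x_iy_i$, and let $\perp$ refer to this pairing. If $n$ is a power of $p$, then $x^{[n]}$ is obtained by raising all coordinates of $x$ to the power $n$. For a variety $W\subseteq\mP^r$ over $\Fqq$ we write $\ov W$ for its image under $x\mapsto x^{[q]}$, and $W_y$ for the cycle $W\cdot y^\perp$. Every statement has a conjugate, with $W$ and $\ov W$ exchanged, which we use without comment.

\begin{theorem}[Natural Embedding Theorem, \cite{KT1}]\label{thm:NET}
A maximal curve of genus at least two is isomorphic to a non-degenerate curve of degree $q+1$ on the Hermitian variety $\langle x,x^{[q]}\rangle=0$ in some $\mP^r$. For each of its points $P$, the hyperplane $(P^{[q]})^\perp$ cuts out $qP+P^{[q^2]}$. Conversely, a geometrically irreducible non-degenerate curve over $\Fqq$ of degree $q+1$ on this variety is non-singular and maximal.
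\end{theorem}

\begin{theorem}[{\cite[Lemma 2.2, Theorems A(ii) and B]{MW}}]\label{thm:MW}
Consider $\Fqq$-maximal curves of genus at least two, with $q\geq125$.
\begin{enumerate}
\item[(i)] Every non-constant $k$-morphism between two of them is defined over $\Fqq$.
\item[(ii)] If $q=n^3$, the only one of genus $g_*(q)$ is the curve of $GK_n$.
\item[(iii)] A separable morphism of degree at most $q/3$ from the Hermitian curve to one of them is Galois.
\end{enumerate}
\end{theorem}

From now on $\X\subset\mP^r$ is a curve as in Theorem \ref{thm:NET}, of genus $g\geq Cq^{3/2}$. If $r=2$ it is the Hermitian curve, so we assume $r\geq3$. We write $A\lesssim B$ or $A=O(B)$ for a bound with an absolute constant, and $A\ll B$ if $A/B$ can be made arbitrarily small by increasing $C$. Note that $1\ll q$. Put
$$Q=q+1,\qquad \theta=(2g-2+2Q)/Q.$$
Let $\varepsilon_0<\dots<\varepsilon_r=q$ be the orders of $\X$. The ramification divisor of \cite{SV} contains all $Q^2+q(2g-2)$ rational points, so
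\begin{equation}\label{eq:SV}
(\varepsilon_1+\dots+\varepsilon_{r-1})(\theta-2)\geq q-r.
\end{equation}

\subsection{Heights and intersection numbers}
Let $K=k(\X)$. The height of a point of projective space over $K$ is the degree of the pullback of $\cO(1)$ to $\X$, and it extends to $\ov K$ as usual. We denote by $\lambda$ the height divided by $Q$. For a linear space, a polynomial or an effective cycle, we apply $\lambda$ to its Pl\"ucker point, its coefficient vector or its Chow form. The height of cycles is additive, and the following bounds are standard.
\begin{itemize}
\item[(H1)] $\lambda(U^\perp)=\lambda(U)$. The span and the intersection of linear spaces $U,U'$ have height at most $\lambda(U)+\lambda(U')$.
\item[(H2)] If a variety $W$ over $k$ meets $U$ properly, then $\lambda(W\cdot U)\leq\lambda(U)\deg W$.
\item[(H3)] If a form $P$ does not vanish on an integral curve $D$, then its zeros on $D$ have total height at most $\lambda(D)\deg P+\lambda(P)\deg D$.
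\end{itemize}
Let $x$ be the generic point of $\X$ and $\ell$ its tangent line. Then
$$\lambda(x)=1,\qquad\lambda(x^{[q]})=q,\qquad\lambda(\ell)=\theta.$$

We also use three geometric facts, all valid in every characteristic.
\begin{itemize}
\item[(G1)] An integral curve of degree $e$ spanning $\mP^N$, $N\geq2$, has arithmetic genus at most $e^2/(2N-2)$. This is Castelnuovo's bound; see \cite{Ba,Ra}.
\item[(G2)] Let $Y$ be a complete intersection surface in a smooth variety, and $Y'$ the minimal resolution of the normalization of a generically reduced component. Then $K_{Y'}$ is the pullback of $\omega_Y$ minus an effective divisor lying over the singular locus of $Y$.
\item[(G3)] Nef classes on a surface satisfy $(A\cdot B)H^2\leq2(A\cdot H)(B\cdot H)$, by the Hodge index theorem.
\end{itemize}

\subsection{A surface containing the curve}

\begin{lemma}\label{lem:lift}
Let $Y\subset\mP^r$ be non-degenerate of dimension $e-1$, with $r>e$. Let $j$ be the least degree of a hypersurface containing a general projection of $Y$ to $\mP^{e+1}$. If $r\geq e+2$, assume that a general projection $Y'\subset\mP^{e+2}$ lies on an $e$-dimensional variety $W'$ that is contained in every hypersurface of degree $j$ through $Y'$. Then $Y$ lies on an $e$-dimensional variety of degree $j$, which is smooth outside a hypersurface of degree $j-1$ not containing $Y$.
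\end{lemma}

\begin{proof}
Let $W_1\subset\mP^{e+1}$ be a hypersurface of degree $j$ containing a general projection of $Y$. By minimality, some partial derivative of its equation does not vanish on $Y$. If $r\geq e+2$, the cone over $W_1$ contains $W'$, so the general projection $W'\to W_1$ is finite and birational. Hence the last coordinate on $Y'$ extends to a section of $\cO(1)$ on the normalization of $W_1$. Doing this for each remaining coordinate maps the normalization birationally onto the required variety.
\end{proof}

\begin{proposition}\label{prop:surface}
The curve $\X$ lies on a surface $S$ over $\Fqq$ of degree $d\lesssim q^2/g$, which is smooth at $x$. In particular $d^2\ll q$ and $d\ll\theta$.
\end{proposition}

\begin{proof}
Let $d$ be the least degree of a surface containing a general projection of $\X$ to $\mP^3$. Applying (G1) to the embedding by forms of degree $d-1$ gives $d\lesssim q^2/g$.

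If $r\geq4$, project $\X$ to $\mP^4$. It lies on cones of degree $d$ with general vertices, and two of these meet transversally at $x$. Let $W'$ be the component of their intersection containing $\X$. On its resolution, (G2) and adjunction give $\X^2\geq Q(\theta-2d+3)>dQ$. Therefore every form of degree $d$ vanishing on $\X$ vanishes on $W'$, and Lemma \ref{lem:lift} gives $S$.

Since $d^2<Q$, the surface $S$ is the zero set of the forms of degree $d$ vanishing on $\X$. So it is defined over $\Fqq$.
\end{proof}

Let $\widetilde S$ be the minimal resolution of the normalization of $S$, with hyperplane class $L$ and canonical class $K_S$. By (G2), $K_S\cdot\X\leq(d-4)Q$. Adjunction and the Hodge index theorem then give
\begin{equation}\label{eq:selfint}
Q(\theta-d+2)\leq\X^2\leq Q^2/d,\qquad\text{so}\qquad d\theta\leq q+d^2.
\end{equation}
Let $\Pi$ be the tangent plane of $S$ at $x$, and put
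$$\pi=\lambda(\Pi),\qquad \kappa=(K_S+3L)\cdot L=2p_a(L)-2+2d.$$
The Pl\"ucker coordinates of the tangent planes are sections of $K_S+3L$. This class is nef by the cone theorem, since $K_S$ is non-negative on the curves contracted by $L$. Using (G3) we get
\begin{equation}\label{eq:pi}
\pi\leq(K_S+3L)\cdot\X/Q\leq\min\{d-1,\ 2\kappa/d\}.
\end{equation}

\begin{lemma}\label{lem:integral}
Let $W\supset\X$ be a variety over $\Fqq$ of dimension at least two and degree at most $d$, smooth at $x$. For general $y\in\ov\X$, and hence for general $y$ in any variety containing $\ov\X$, the cycle $W_y$ is integral and spans $y^\perp$. For general $y\in\ov W$, the hyperplane $y^\perp$ is transversal to $\X$.
\end{lemma}

\begin{proof}
The incidence scheme $I\subset W\times\ov\X$ is finite of degree $Q$ over $W$. Its fibre over $x$ consists of $x^{[q]}$ and $x^{[1/q]}$, with multiplicities $1$ and $q$. At the first point $I$ is \'etale over $W$, and at the second it is smooth over $\ov\X$. So $I$ is generically reduced, and if it is reducible then one component has degree one over $W$. That would give a non-constant map $W\dashrightarrow\ov\X$, which is impossible because the curve sections of $W$ have genus at most $d^2<g$.

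Thus $I$ is irreducible and generically \'etale over $W$, which is the conjugate of the last claim. The generic fibre of $I\to\ov\X$ is irreducible and has the smooth rational point $y^{[q]}$, so it is a geometrically integral cycle. Another linear form vanishing on it would have the same divisor on the normalization of $W$, and so would be proportional to $y$.
\end{proof}

\begin{lemma}\label{lem:residual}
\begin{enumerate}
\item[(i)] We have $\ov S\cdot\ell^\perp=x^{[q]}+y_1+\dots+y_{d-1}$ with $\sum\lambda(y_i)\leq d^2$. In particular $x^{[q]}$ is a simple point of this cycle. Moreover $q\leq d\theta$.
\item[(ii)] If $y_i\notin\Pi^\perp$, then $\lambda(y_i)\geq\theta-d$.
\item[(iii)] The curve $S_{x^{[q]}}$ is smooth at $x$. Every hyperplane other than $(x^{[q]})^\perp$ has contact at most $d$ with $\X$ at $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
The intersection in (i) is proper by Lemma \ref{lem:integral}, and its height is at most $d\theta\leq q+d^2$ by (H2). This gives (i). In (ii) we have $\ell=\Pi\cap y_i^\perp$, so (H1) applies.

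By (H1) there is a line through $x$ in $\Pi$ of height at most $d$. So by (H2) the points of $\ov S\cap\Pi^\perp$ have height at most $d^2$. Thus $x^{[q]}\notin\Pi^\perp$, and $S_{x^{[q]}}$ is smooth at $x$. This integral curve of degree $d$ has contact $q$ with $\X$, so it lies in every hyperplane having contact greater than $d$ with $\X$ at $x$.
\end{proof}

\begin{lemma}\label{lem:moving}
Let $R$ be the general member of a non-constant irreducible family of integral curves on $\widetilde S$, each contained in a hyperplane section. Then $R$ meets $\X$ in at least $\theta/4$ moving points, counted with multiplicity.
\end{lemma}

\begin{proof}
The curve $R$ is nef, so $R^2\leq R\cdot L\leq d$, and (G3) gives $R\cdot\X\geq\X^2/(2Q)$. The fixed part of $R|_\X$ lies in the intersection of two members of the family, so it has degree at most $d$. Now use \eqref{eq:selfint}.
\end{proof}

\section{The tangent map}

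For $W$ as in Lemma \ref{lem:integral} and a smooth point $z\in W$, the \emph{tangent map}
$$\tau_z:\ov W_z\dashrightarrow\mP(T_z^*W)$$
sends $y$ to the tangent space of $W_y$ at $z$. For $y\in\ov W$ we define $\tau_y$ on $W_y$ in the same way. In this section $W=S$.

\begin{proposition}\label{prop:dichotomy}
One of the following holds.
\begin{enumerate}
\item[(A)] The map $\tau_z$ is birational for general $z\in\X$ and for general $z\in S$.
\item[(B)] We have $\pi\gtrsim q/d^2$ and $\kappa\gtrsim q/d$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\delta$ be the degree of $\tau_x:y\mapsto\Pi\cap y^\perp$. Consider the incidence divisor in the product of $\X$ with the resolution of $\ov S$. Take the minimal resolution of its normalization, and blow up further to resolve $\tau_x$. On the resulting surface $Y\to\X$, let $f$ be the class of a fibre and $\ov L$ the hyperplane class of $\ov S$. Let $M$ be the Pl\"ucker class of the lines $\Pi\cap y^\perp$, and $\Gamma$ the section $y=x^{[q]}$. The classes $\ov L$ and $M$ are nef, and
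$$\ov L\cdot f=d,\quad M\cdot f=\delta,\quad \ov L^2=dQ,\quad \ov L\cdot\Gamma=qQ,\quad M\cdot\Gamma=\theta Q.$$

The map $\tau_x$ is separable by Lemma \ref{lem:residual}(i). So the function field of the generic fibre is generated by $\tau_x$ and a function of degree at most $d$, and the fibre has arithmetic genus at most $(\delta-1)(d-1)$. Since $Y\to\ov S$ is separable, $K_S\cdot L\leq K_Y\cdot f$. Therefore
\begin{equation}\label{eq:kappa}
\kappa\leq3d\delta.
\end{equation}

Suppose that $\delta\geq2$. The base divisor of $\tau_x$ is effective of class $\ov L-M+\pi Qf$. Intersecting with $\ov L$ gives $M\cdot\ov L\leq d(1+\pi)Q$. Intersecting with $\Gamma$ shows that at most $qQ$ of the blow-ups resolving $\tau_x$ are centred on $\Gamma$. By (G2), adjunction and \eqref{eq:pi},
$$-\Gamma^2\leq q(K_S+L)\cdot\X+Q+qQ\lesssim\kappa qQ/d.$$
The classes $A=M-(\delta/d)\ov L$ and $B=\Gamma-\ov L/d$ are orthogonal to $f$, and
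$$-A^2\leq2\delta(1+\pi)Q,\qquad -B^2\lesssim\frac{\kappa qQ}{d},\qquad -A\cdot B\geq Q\Bigl(\frac{\delta(q-1)}d-\theta\Bigr)\geq\frac{\delta qQ}{3d}.$$
The Hodge index theorem gives $(A\cdot B)^2\leq A^2B^2$, so $\delta q/d\lesssim(1+\pi)\kappa$. With \eqref{eq:kappa} and \eqref{eq:pi} this yields (B).

Suppose now that $\delta=1$, and let $\delta'$ be the degree of $\tau_z$ for general $z\in S$. Take a general hyperplane section of $S$. On its normalization let $\mathcal U\subset\mathcal V$ be the bundles of ranks $2$ and $3$ given by its tangent lines and by the tangent planes of $S$. Both have degree at least $-\kappa$. Fix a general vector $\zeta$. For $w\in\mathcal V$, evaluate the Chow form of $\ov S$ on $\mathcal U$ and $t\zeta+w$. The result is
$$\prod_{y\in\ov S\cdot\mathcal U^\perp}\bigl(t\langle\zeta,y\rangle+\langle w,y\rangle\bigr).$$
Generically, exactly $\delta'$ of these points $y$ lie outside $\mathcal V^\perp$. So the coefficient of $t^{d-\delta'}$ is a non-zero section of $(\det\mathcal U)^{-d}\otimes(\mathcal V/\mathcal U)^{-\delta'}$. This bundle has degree at most $d\kappa\leq3d^2<Q$. At each of the $Q$ points on $\X$, at most one $y$ lies outside $\mathcal V^\perp$, because $\delta=1$. If $\delta'\geq2$, the section would vanish at all these points. Hence $\delta'=1$, and (A) holds.
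\end{proof}

\section{Quotients of projective space and the Hermitian cover}

\subsection{Recognizing a quotient}

\begin{lemma}\label{lem:linear}
Let $e\geq2$, let $Y$ be irreducible, and let $f_1,f_2:Y\dashrightarrow\mP^e$ be generically \'etale. If $f_2$ maps $f_1^{-1}(H)$ into a hyperplane for a general hyperplane $H$, then $f_2=A\circ f_1$ for a projectivity $A$.
\end{lemma}

\begin{proof}
The hyperplane $H'$ so obtained is again general. By Bertini's theorem, $f_1^{-1}(H)$ and $f_2^{-1}(H')$ are integral, so they are equal. Hence $f_1$ and $f_2$ are defined by the same linear system.
\end{proof}

\begin{proposition}\label{prop:quotient}
Let $W$ be as in Lemma \ref{lem:integral}, of dimension $e$. Suppose that a generically \'etale map $\rho:\mP^e\dashrightarrow W$ sends a general hyperplane onto a section $W_y$ with $y\in\ov W$. Then $\X$ is a Galois quotient of a curve $\X'\subset\mP^e$ as in Theorem \ref{thm:NET}.
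\end{proposition}

\begin{proof}
Write $y=N(\eta)$ for the point attached to the hyperplane $\eta^\perp$. The rational map $N:\mP^e\dashrightarrow\ov W$ is generically finite. For general $\xi$ it maps $\xi^\perp$ onto the irreducible variety $\ov W_{\rho(\xi)}$. Hence, for a general incident pair $(z,y)$, each point of $\rho^{-1}(z)$ lies on a hyperplane that maps onto $W_y$. So $\rho^{-1}(W_y)$ is a union of hyperplanes.

By Lemma \ref{lem:linear}, every dominant component of $\mP^e\times_W\mP^e$ is the graph of a projectivity. Thus $\rho$ is Galois with a group $G$ of projectivities. A general $y^\perp$ does not contain the image of any of the finitely many divisors along which $\rho$ is not \'etale. It follows that, with suitable scaling,
$$\langle\rho(\xi),N(\eta)\rangle=\prod_{\gamma\in G}\langle\gamma\xi,\eta\rangle.$$
In particular $\rho$ is a finite morphism given by forms of degree $|G|$, and $N$ is generically \'etale. Both $N$ and the conjugate of $\rho$ pull the sections $\ov W_z$ back to unions of hyperplanes, so by Lemma \ref{lem:linear} they differ by a projectivity $A$. Therefore
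\begin{equation}\label{eq:factor}
\langle\rho(\xi),\rho(\xi')^{[q]}\rangle=\prod_{\gamma\in G}\langle\gamma\xi,A\xi'^{[q]}\rangle.
\end{equation}

Let $\X'$ be a component of $\rho^{-1}(\X)$. One factor of \eqref{eq:factor} vanishes for $\xi=\xi'\in\X'$. By Lang's theorem we can choose coordinates in which this factor is $\langle\xi,\xi'^{[q]}\rangle$. The curve $\X'$ is non-degenerate, since $\X$ is. It has hyperplanes of contact at least $q$, so $\deg\X'\geq q$. Its stabilizer $G_0$ acts faithfully on it, with quotient birational to $\X$, and so $|G|\deg\X'=|G_0|Q$. Hence $G_0=G$, $\deg\X'=Q$ and $\X'=\rho^{-1}(\X)$.

Finally, let $\xi'$ be general and $\langle\xi,\xi'^{[q]}\rangle=0$. By \eqref{eq:factor}, both $\rho(\xi')^{[q^2]}$ and $\rho(\xi'^{[q^2]})$ are orthogonal to $\rho(\xi)^{[q]}$. As $\xi$ varies, the points $\rho(\xi)^{[q]}$ span a hyperplane, so $\rho(\xi')^{[q^2]}=\rho(\xi'^{[q^2]})$. Thus $\rho$ and $\X'$ are defined over $\Fqq$. Theorems \ref{thm:NET} and \ref{thm:MW}(i) finish the proof.
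\end{proof}

\subsection{The points of $\X$ on a general section}

For the rest of this section assume (A). There is an open set $U\subset\ov S$ meeting $\ov\X$ on which the inverses of the maps $\tau_y$ form a morphism $\mP(T^*U)\to\widetilde S$. Indeed, they are given by binary forms of degree $d$, which acquire no common zero over a general point of $\ov\X$, since they still parametrize a curve of degree $d$.

Let $y$ be the generic point of $U$, and let $c(\sigma)$ be this parametrization of $S_y$. Let $c^{(q)}$ be obtained by raising its coefficients to the power $q$, and put
$$H(\sigma,\sigma')=\langle c(\sigma),c^{(q)}(\sigma')\rangle.$$
The pullback of $\X$ to $\mP(T^*U)$ is given by a binary form $\mathcal P(\sigma)$ of degree $Q$.

\begin{proposition}\label{prop:frob}
We have $\mathcal P(\sigma)=B(\sigma,\sigma^q)$, where $B$ has bidegree $(1,1)$ and divides $H$. The determinant of $B$ vanishes to order exactly one along $\ov\X$.
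\end{proposition}

\begin{proof}
Choose local coordinates $(t,u)$ on $\widetilde S$ with $\X=\{u=0\}$, and let $(\bar t,v)$ be the conjugate coordinates. Put $t_0=t(x)$. We work over $K[[v]]$, along the arc $y(v)$ on which $\bar t=t_0^q$. Thus $y(0)=x^{[q]}$.

Near $x$, the curve $S_{y(v)}$ is a graph $u=u(h,v)\in K[[h,v]]$, where $h=t-t_0$. Let $\sigma$ be its unique function of degree one with $\sigma=h+O(h^3)$. Scale $\mathcal P=\sum A_j(v)\sigma^j$ so that the unit $\mathcal P/u$ equals $1$ at $h=0$. Modulo $v$, the form $\mathcal P$ vanishes to order exactly $q$ at $\sigma=0$. Put
$$l=A_q+A_{q+1}\sigma,\qquad l'=A_0+A_1\sigma,\qquad B=l\sigma'+l'.$$

Suppose that $\mathcal P\neq B(\sigma,\sigma^q)$. Then
$$\mathcal P=l\sigma^q+l'+v^i\mathcal R,\qquad \mathcal R|_{v=0}=\alpha\sigma^j+\text{higher terms},$$
with $i\geq1$, $2\leq j<q$ and $\alpha\in K^\times$.

\medskip\noindent\emph{Claim 1:} $j\leq2d$.

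The polynomial $H_0=l^dH(\sigma,-l'/l)$ has degree at most $2d<q$. The ring $K[[v,\sigma]]/(\mathcal P)$ is free over $K[[v]]$ with basis $1,\dots,\sigma^{q-1}$. In this ring $H(\sigma,\sigma^q)=0$, because $\X$ lies on the Hermitian variety. Moreover $\partial H/\partial\sigma'$ is a unit, because $x^\perp$ is transversal to $\ov\X$ at $x^{[q]}$. Since $-l'/l=\sigma^q+v^i\mathcal R/l$ in this ring, $H_0$ is a unit times $v^i\mathcal R$ there. Hence $v^i$ divides the polynomial $H_0$, and $(H_0/v^i)|_{v=0}$ has order $j$ in $\sigma$. This proves the claim.

\medskip
The span of $1,\sigma,\sigma^q,\sigma^{q+1}$ is a $GL_2$-stable space of binary forms. So the class of $\mathcal P$ modulo this span is, up to a unit, a section of a vector bundle on $U$, and $i$ is its order along $\ov\X$. A change of $(t,u)$ acts at $v=0$ by a substitution $\sigma\mapsto\mu\sigma/(1+\mu'\sigma)$, which preserves $j$. Thus $\alpha$ transforms like $u/(v^ih^j)$. In other words, it is a rational section of $\omega_\X^j\otimes\mathcal N^{1-qi}$, where $\mathcal N$ is the normal bundle of $\X$ in $\widetilde S$.

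Let $s(t,u;\bar t,v)$ be the pairing $\langle\ ,\ \rangle$ in local coordinates, and put $a=\partial_us(t_0,0;t_0^q,0)$. This defines a regular section of $L^Q\otimes\mathcal N^{-1}$ on $\X$, which is non-zero by Lemma \ref{lem:residual}(iii).

\medskip\noindent\emph{Claim 2:} $a^{j+2i}\alpha$ has no poles.

Take the coordinates centred at a given point of $\X$, and let $\cO=k[[t_0]]$. Substitute $h=ah'$, $u=au'$ and $v=a^2v'$ in $s/a^2$. This gives a series in $\cO[[h',u',v']]$ without constant term, in which $u'$ has coefficient $1$. Hence $u'\in\cO[[h',v']]$.

Now give $v'$ a value in the open unit disc of a complete algebraic closure of $k((t_0))$. With finitely many exceptions $y(v)\in U$, and the graph embeds the disc $|h'|<1$ in the smooth locus of $S_{y(v)}$. So $\sigma$ has one zero and at most one pole on this disc, counted with multiplicity. The series $h/\sigma=1+O(h'^2)$ therefore converges on the disc and has at most one zero. As it has no linear term, its Newton polygon shows that all its coefficients are integral. Thus $\sigma$ maps the disc isomorphically onto $|\sigma|<|a|$.

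The function $\mathcal P/u$ has neither zeros nor poles on the disc, so it has absolute value $1$. It follows that $|\mathcal P|\leq1$ there, and so $|a^jA_j(a^2v')|\leq1$. Finally, $A_j(a^2v')$ lies in the fraction field of $\cO[[v']]$, since it is a rational expression in functions on $U$ and in Taylor coefficients of $u$ and $\tau_{y(v)}$. The bound then forces $a^jA_j(a^2v')\in\cO[[v']]$, by Weierstrass preparation. Its coefficient of $v'^i$ is $a^{j+2i}\alpha$, which proves the claim.

\medskip
By Claim 2, $j(2g-2)+(j+2i)Q^2\geq(qi-1)\X^2$. By Claim 1 the left side is $O(idq^2)$, while the right side is $\gtrsim iq^3/d$. This contradicts $d^2\ll q$.

Hence $\mathcal P=B(\sigma,\sigma^q)$, and the computation in Claim 1 now gives $H_0=0$. Since $\langle c(\sigma),y(v)\rangle=0$, solving $H=0$ for $\sigma'$ modulo $v^2$ gives
$$-\frac{l'}{l}\equiv v\,\frac{\langle c(\sigma),\partial_vy\rangle}{\langle c(\sigma),\partial_{\bar t}y\rangle}\pmod{v^2}.$$
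The last fraction is $\tau_{y(0)}$, which is not constant. So $\det B$ has order one in $v$. In particular $B$ is irreducible, and it divides $H$ because $H_0=0$.
\end{proof}

\subsection{The covering plane}

\begin{proposition}\label{prop:hermitian}
In case (A), $\X$ is a Galois quotient of the Hermitian curve.
\end{proposition}

\begin{proof}
Let $\widehat S$ be the normalization of $\ov S$ in the splitting field of $\mathcal P$, with Galois group $\mathcal G$. By Proposition \ref{prop:frob} and Lang's theorem, there is a coordinate over $\widehat S$ in which the roots of $\mathcal P$ are the points of $\mP^1(\F_q)$. The group $\mathcal G$ acts faithfully on this coordinate, through $PGL_2(\F_q)$. Let $\widehat Z$ be the normalized incidence variety in $\widetilde S\times\widehat S$. It is birational to $\mP^1\times\widehat S$.

\medskip\noindent\emph{Claim:} Let $E\subset\widehat S$ be a curve not lying over $\ov\X$. Then a prime divisor of $\widehat Z$ over $E$ that dominates $\widetilde S$ corresponds to $\mP^1\times E$.

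After a finite extension of the local ring of $E$, choose a regular semistable model of $\mP^1$ dominating both $\widehat Z$ and $\mP^1\times\widehat S$. The given divisor yields a component $R'$ of the special fibre that maps onto a moving curve $R\subset\widetilde S$. By Lemmas \ref{lem:moving} and \ref{lem:residual}(iii), $R$ meets $\X$ in at least three distinct points.

The pullback of $\X$ to the model consists of the sections $\mP^1(\F_q)$ and of vertical curves contracted to points of $\X$. Every connected component of its vertical part meets one of these sections. Otherwise it would have self-intersection zero, and so would be the whole fibre. Hence three of the sections specialize in three different directions from $R'$. Only the component $\mP^1\times E$ has this property, which proves the claim.

\medskip
Let $z$ be the generic point of $S$. By (A), the normalization $\Delta$ of $\ov S_z$ is a projective line over $k(z)$. Let $\widehat\Delta\to\Delta$ be the fibre of $\widehat Z$ over $z$. By the claim, its closed points not over $\ov\X$ are divisors of $\mP^1\times\widehat S$. No non-trivial element of $\mathcal G$ fixes such a divisor pointwise, so $\widehat\Delta\to\Delta$ is \'etale away from $\ov\X$.

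Define a $\mP^1$-bundle $\Sigma\to\Delta$ as $(\mP^1\times\widehat\Delta)/\mathcal G$ away from $\ov\X$, and as the pullback of $\mP(T^*U)$ near $\ov\X$. It has a rational map to $S$ and a section $\Sigma_0$ along which this map is defined and equal to $z$. The divisor $\mathcal P=0$ on $\Sigma$ is disjoint from $\Sigma_0$. Placing $\Sigma_0$ at infinity, we write it as $w^{q+1}+a_1w^q+a_qw+a_{q+1}=0$. Its determinant $a_{q+1}-a_1a_q$ is a section of a line bundle of degree $-Q\Sigma_0^2$. It vanishes only at the $Q$ points of $\ov S_z\cap\ov\X$, and there simply. Hence $\Sigma_0^2=-1$.

Contracting $\Sigma_0$ gives a map $\rho:\mP^2\dashrightarrow S$ over $k(z)$, defined by forms of degree $d$. It is \'etale at the image of $\Sigma_0$, by (A). Its degree is $\deg\ov S_z=d$, and $\deg S=d$, so it has no base points. Taking norms to the normalization of $S$, we get a map $N:l\mapsto\rho_*l$ from the dual plane to $|L|$. It is given by forms of degree $d$ over $k(z)$.

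Now let $y$ be the generic point of $\ov S$, put $\mathcal K=k(y)$, and take $z=y^{[q]}$, so that $k(z)=\mathcal K^q$. Then $c^{(q)}$ parametrizes $\ov S_z$. Since $B$ divides $H$, the equation $B=0$ defines a curve of incident pairs $(c(\sigma),c^{(q)}(\sigma'))$. At a root of $\mathcal P$ such a pair is $(P,P^{[q]})$ with $P$ generic on $\X$. By Lemma \ref{lem:residual}(iii), $\Sigma$ is locally isomorphic to the incidence surface there. So the curve lifts to a curve $l\subset\mP^2$ over $\mathcal K$, which $\rho$ maps birationally onto $S_y$. Comparing degrees, $l$ is a line and $N(l)=y$.

The two affine coordinates of $l$ therefore generate $\mathcal K$ over $\mathcal K^q$. This extension has degree $q^2$, so they satisfy no relation of degree less than $q$ over $\mathcal K^q$. A form of degree $d$ vanishing on $\ov S\subset|L|$ pulls back under $N$ to a relation of degree $d^2<q$, and hence to zero. Thus $N$ maps all lines into $\ov S$. Specialize $z$ to a general point of $S(k)$ and apply Proposition \ref{prop:quotient}.
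\end{proof}

\section{Space curves and the Giulietti--Korchm\'aros curve}

In this section and the next we assume (B) and $g\geq Cq^{13/8}$. Put $b=d^3/q$. By (B), \eqref{eq:pi} and Proposition \ref{prop:surface},
\begin{equation}\label{eq:b}
1\lesssim b,\qquad b^3\ll d,\qquad \pi\gtrsim d/b,\qquad \kappa\gtrsim d^2/b.
\end{equation}

\begin{proposition}\label{prop:space}
If $r=3$, then $q=n^3$ and $\X$ is the curve of $GK_n$.
\end{proposition}

\begin{proof}
Let $n=\varepsilon_2$. By Lemma \ref{lem:residual}(iii), \eqref{eq:SV} and \eqref{eq:selfint},
\begin{equation}\label{eq:dn}
0\leq d-n\lesssim b.
\end{equation}
In particular $n>2$. So $n$ is a power of $p$ and $\ell$ is defined over $K^n$; see \cite{SV,GV}. Let $f$ be the equation of $S$ and $\gamma=\nabla f$ its Gauss map, so that $\gamma(x)=\Pi^\perp$.

\medskip\noindent\emph{Step 1: $\gamma$ is highly inseparable.}
Let $j$ be the multiplicity at a general point $z\in S$ of the section by the tangent plane. The tangent cone of this section is given by the coefficient of $t^j$ in $f(z+tw)$, where $w$ runs over tangent vectors of degree $d-1$ in $z$. This coefficient has degree at most $jd$ in $z$. If it vanishes on $\X$ for all $w$, then $Q\leq jd^2$. If it does not and $j<n$, then $\ell$ is a line of the cone at $x$, so $\theta\lesssim jd$. In every case $j\gtrsim d/b$.

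Write $\gamma=G^{[\nu]}$, with $\nu$ a power of $p$ as large as possible. As $\gamma$ is constant to order $j-1$ at a general point, $\nu\geq j-1\gtrsim d/b$. Conversely $j\geq\nu$, so $\nu\leq d$.

We will use the following observation. If an $N$-th power in $k(S)$ vanishes on $\X$ and is a quotient of forms of degree less than $NQ/d$, then it is zero. Since $d^3\ll\nu Q$, this shows that every form of degree at most $d$ vanishing at $\gamma(x)$ vanishes on $\gamma(S)$.

By Lemma \ref{lem:residual}, all but $O(b)$ of the points $y_i$ equal $\gamma(x)$. So $\ell^\perp$ meets $\ov S$ at $\gamma(x)$ with multiplicity at least two. In particular $\gamma(S)\subseteq\ov S$.

\medskip\noindent\emph{Step 2: if $\gamma(S)$ is a curve $E$, then $S$ is a cone and $E$ is a plane section of $\ov S$ avoiding the vertex.}
Factor $\gamma$ through a map $S\dashrightarrow E_0$ to a smooth curve, with integral general fibre $R$. Take an affine coordinate $\varphi$ of $G$ with $d\varphi\neq0$. The tangent direction of $R$ is given by the $2$-forms $d\varphi\wedge dz_i$, where the $z_i$ are affine coordinates on $S$. These are sections of $K_S+2dL$, so they do not all vanish on $\X$, and they define a direction of height $O(d)$ at $x$. This direction is therefore not that of $\ell$, and $G$ is separable on $\X$.

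If $\nu<n$, then applying the $\nu$-th Hasse derivative to $\langle\ell,G^{[\nu]}\rangle=0$ shows that $\ell^\perp$ is the tangent line of $E$ at $\gamma(x)$. It then contains $P^{[q]}$ for each moving point $P$ of $R\cap\X$, where $R$ is the fibre through $x$. There are more than $d$ of these by Lemma \ref{lem:moving}, contradicting Lemma \ref{lem:residual}(i). Hence $\nu=n$.

A general tangent plane now contains $R$ with multiplicity at least $n>d/2$. So $R$ is a line, and $E_0\to E$ is purely inseparable of degree $n$. A general member of $|L|$ maps isomorphically onto $E_0$, so the geometric genus $g_0$ of $E$ satisfies
\begin{equation}\label{eq:E}
n\deg E\leq\kappa=2g_0-2+2d\leq d(d-1).
\end{equation}
By \eqref{eq:b}, $g_0$ is large, and hence so is $\deg E$. If $E$ were not planar, (G1) would give $2g_0\leq(\deg E)^2/2\leq0.6\,n\deg E$, contradicting \eqref{eq:E}. So $E\subset V^\perp$ for a point $V$.

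If $V\notin R$, then projection from $V$ maps $R$ onto the line of $\mP^2$ given by $\gamma(R)$. This projection would then have degree at least $n\deg E>d$ on $S$, which is impossible. So $S$ is a cone with vertex $V$. Finally, $E$ is an irreducible plane curve of degree greater than one on the cone $\ov S$, so it is a full plane section avoiding the vertex.

\medskip\noindent\emph{Step 3: factoring the Frobenius map.}
Whether or not $\gamma(S)$ is a curve, it is not contained in the singular locus of $\ov S$. By Step 1, $\ov S$ is then smooth at $\gamma(x)$, and $\ell^\perp$ is tangent to it there. Let $\ov\gamma$ be the Gauss map of $\ov S$, and put $\mu=\ov\gamma\circ\gamma:S\dashrightarrow S$. We obtain $\mu(x)\in\ell$, and so $\langle\mu(x),x^{[q]}\rangle=0$. In affine coordinates, the function $\langle\mu(z),z^{[q]}\rangle$ is a $\nu^2$-th power and a quotient of forms of degree at most $d^2+q$. Since $d\ll\nu^2$, the observation gives
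\begin{equation}\label{eq:mu}
\langle\mu(z),z^{[q]}\rangle=0\quad\text{on } S.
\end{equation}

Suppose that $\gamma$ is dominant. Then $\deg G\leq(d/\nu)^2$. So $k(S)^N$ is separable over $\mu^*k(S)$ for a power $N$ of $p$ with $N\leq\nu^2(d/\nu)^4\lesssim d^2b^2\ll q$. We can therefore differentiate \eqref{eq:mu} with respect to $\mu(z)$, treating $z^{[q]}$ as a constant. This shows that $(z^{[q]})^\perp$ is the tangent plane at $\mu(z)$.

By specialization, $S_{x^{[q]}}$ has multiplicity at least $\nu$ at $\mu(x)$, and $\mu(x)\neq x$ by Lemma \ref{lem:residual}(iii). Intersecting this plane curve with $\ell$ gives $n+\nu\leq d$, contradicting \eqref{eq:dn}.

So Step 2 applies. Now $\gamma:\ov E\to E$ and $\ov\gamma:E\to\ov E$ are purely inseparable of degree $n$. Differentiating \eqref{eq:mu} on $\ov E$ as before, we see that $(z^{[q]})^\perp$ is tangent to $\ov E$ at $\mu(z)$. It also contains $V$, as $z^{[q]}\in E$. Hence $z^{[q]}=\gamma\ov\gamma\gamma(z)$ on $\ov E$, and comparing degrees gives $q=n^3$.

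\medskip\noindent\emph{Step 4: the genus.}
Now $b=O(1)$ and $\deg E=d$. By \eqref{eq:dn} and \eqref{eq:E}, $d=n+i$ with $1\leq i=O(1)$. Projecting $\X$ from $V$ shows that $d$ divides $n^3+1$ if $V\notin\X$, and $n^3$ if $V\in\X$. So $d$ divides $i^3-1$ or $i^3$, respectively. As $d$ is large, $i=1$ and $V\notin\X$.

Equality now holds in \eqref{eq:E}, so $S$ is the cone over a smooth curve. Since $\X$ avoids the vertex, it is numerically equivalent to $(Q/d)L$. Thus
$$2g-2=Q^2/d+(d-4)Q=Q(n^2-2),$$
that is, $g=g_*(q)$. Theorem \ref{thm:MW}(ii) completes the proof.
\end{proof}

\section{The threefold and the proof of the main theorem}

We keep the assumptions of Section 5 and suppose that $r\geq4$. In this section the generic point of $\X$ and its tangent line are called $x_0$ and $\ell_0$, and $y_0=x_0^{[q]}$.

\subsection{A threefold containing the surface}

\begin{lemma}\label{lem:T}
The surface $S$ lies on a threefold $T$ over $\Fqq$, smooth at $x_0$, whose degree $m$ satisfies $m^3\ll d$, $m^2\ll\pi$ and $m\pi\lesssim d$.
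\end{lemma}

\begin{proof}
Let $m$ be the least degree of a hypersurface containing a general projection of $S$ to $\mP^4$, and let $i=m-1$. A general form of degree $i$ cuts out on $\widetilde S$ an integral curve of arithmetic genus at least $i(\kappa-2d)/2$. Its image under the $i$-th Veronese map has degree $i^2d$ and spans a space of dimension at least $\binom{i+4}4-2$. By (G1), $m\lesssim d^2/\kappa\lesssim b$. The three estimates follow from \eqref{eq:b} and \eqref{eq:pi}.

If $r\geq5$, project $S$ to $\mP^5$. The forms of degree $m$ vanishing on it have a zero set of dimension at most three. Since $d>m^3$, the surface is not a component of this set. So Lemma \ref{lem:lift} gives $T$. A form of degree at most $m$ that vanishes on $\X$ vanishes on $S$, and then on $T$. Hence $T$ is defined over $\Fqq$ and smooth at $x_0$.
\end{proof}

Let $\mathcal M$ be the variety of triples $(x,y,\ell)$, where $y\in\ov T$, the point $x$ is a smooth point of $T$ and of $T_y$, and $\ell$ is a tangent line of $T_y$ at $x$. It is irreducible by Lemma \ref{lem:integral}, and it contains the \emph{special triple} $(x_0,y_0,\ell_0)$. We describe $\ell$ by its direction in three general affine coordinates. Call a polynomial over $k$ \emph{small} if it has degree $O(m^2)$ in $x$ and $y$, and is homogeneous of degree $O(m)$ in this direction.

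The inverse of a general projection of $T$ to $\mP^4$ is given by forms of degree $m$, because the partial derivatives of the equation lie in the conductor. So the Jacobians of $T$, of $\ov T$ and of the linear sections used below have degree $O(m)$ in $x,y$ and $O(1)$ in $\ell$. By implicit differentiation, their Taylor coefficients of order at most $m$ are small polynomials divided by powers of these Jacobians.

\begin{lemma}\label{lem:generic}
A small polynomial $P$ that vanishes at the special triple vanishes on $\mathcal M$.
\end{lemma}

\begin{proof}
The polynomial $P(x_0,y,\Pi\cap y^\perp)$ in $y$ has degree $O(m^2)$ and height $O(m^2+m\pi)=O(d)$. It vanishes at $y_0$, which has height $q\gg d^2$. By (H3) it vanishes on $\ov S_{x_0}$. Since $m^3\ll d$, it then vanishes on the integral surface $\ov T_{x_0}$.

Suppose that $P$ does not vanish on the fibre of $\mathcal M$ over $x_0$. Points of height at most $1$ are dense in $\ov T_{x_0}$, by (H2) applied to general constant linear sections. Choose two such points $y,y'\notin\Pi^\perp$, at which $P$ is not identically zero in $\ell$, with $\Pi\cap y^\perp\neq\Pi\cap y'^\perp$. These two lines are roots of $P$, so they have height $O(m^2)$. They span $\Pi$, contradicting $m^2\ll\pi$.

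Now take a general $y\in\ov T(k)$. For $x\in T_y$, define $\ell(x)$ by a general constant linear condition on its direction. Then $P(x,y,\ell(x))$ has degree $O(m^2)$ in $x$, and it vanishes at the $Q$ points of $\X\cap y^\perp$. By B\'ezout's theorem it vanishes on $S_y$, and then on $T_y$.
\end{proof}

\subsection{Lines on the threefold}

Let $(x,y,\ell)\in\mathcal M$. If $\ell^\perp$ is transversal to $\ov T$ at $y$, let $D$ be the component of $\ov T\cap\ell^\perp$ through $y$, and $\ell'$ its tangent line at $y$. If moreover $\ell'^\perp$ is transversal to $T$ at $x$, let $\Lambda$ be the component of $T\cap\ell'^\perp$ through $x$. Both curves have degree at most $m$.

The form $\langle\ ,\ \rangle$ pairs the tangent plane of $T_y$ at $x$ with that of $\ov T_x$ at $y$. This pairing is the differential of both $\tau_x$ and $\tau_y$. The two transversality conditions hold exactly when it has rank two.

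\begin{lemma}\label{lem:lines}
For a general triple the pairing has rank two, and every point of $\Lambda$ is orthogonal to every point of $D$.
\end{lemma}

\begin{proof}
Consider first the special triple. By Lemma \ref{lem:residual}(i), $D$ is defined, so the pairing is not zero. By (H2), $\lambda(D)\leq m\theta$. Let $t$ be a general affine coordinate. The $i$-th Hasse derivative of $x_0$ with respect to $t$ has height $O(i\theta)$, since its finite poles are bounded by $2i-1$ times the zero divisor of $dt$. If this vector were not orthogonal to $D$ for some $i\leq m$, then (H3) would give $q=\lambda(y_0)\lesssim m^2\theta\ll q$. Hence
\begin{equation}\label{eq:contact}
\text{every hyperplane $y'^\perp$ with $y'$ in the span of $D$ has contact $>m$ with $\X$ at $x_0$.}
\end{equation}

Suppose that the pairing has rank one at the special triple. By Lemma \ref{lem:generic} it then has rank one generically, so $\ell'$ is its kernel and depends only on $(x,y)$. Let $\dot y(x,y)$ be a second point of $\ell'$. For general $(x,y)$, the form $\langle\,\cdot\,,\dot y\rangle$ is non-zero on $T_y$ by Lemma \ref{lem:integral}, so it vanishes at $x$ to some order $i\leq m$. By Lemma \ref{lem:generic} the order at $(x_0,y_0)$ is also $i$. By \eqref{eq:contact} the leading form there vanishes on $\ell_0$. By Lemma \ref{lem:generic} again, the leading form vanishes identically, which is absurd.

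So $\Lambda$ is defined at the special triple. By \eqref{eq:contact} it has contact greater than $m$ with $\X$, and hence with $y'^\perp$ for each $y'\in D$. Thus $\Lambda\perp D$.

For any triple, $\Lambda\perp D$ is equivalent to the vanishing of the coefficients of $h^ih'^{i'}$, for $i,i'\leq m$, in $\langle\Lambda(h),D(h')\rangle$, where $h,h'$ are local parameters at $x,y$. Lemma \ref{lem:generic} transfers this from the special triple to a general one.
\end{proof}

\begin{proposition}\label{prop:threefold}
The curve $\X$ is a Galois quotient of a curve $\X'\subset\mP^3$ as in Theorem \ref{thm:NET}.
\end{proposition}

\begin{proof}
All points and directions in this proof are general. The maps $\tau_x$ and $\tau_y$ are generically \'etale, so by Bertini's theorem $D$ and $\Lambda$ are full inverse images of lines under them. In particular $D$ depends only on $(x,\ell)$. So does $\Lambda=\Lambda(x,\ell)$, as it is the only component of $T\cap D^\perp$ through $x$. We call these curves $\Lambda$ \emph{lines}.

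The lines $\Lambda(x,\ell)$ with $\ell\subset\tau_x(y)$ sweep out $T_y$, so $\tau_x(y)$ determines $y$. Hence $\tau_x$ is birational, and by conjugation so is $\tau_y$. Thus $\tau_y$ identifies $T_y$ birationally with $\mP^2$, taking lines to lines. Moreover, two lines through a point lie on a common $T_y$.

Fix a pair $(\Lambda_0,D_0)$ and two points $x_1,x_2\in\Lambda_0$. Let
$$T'=\{(x,y):y\in D_0,\ x\in T_y\},$$
and let $\rho:T'\to T$ be the projection. It is generically \'etale, because a tangent vector of $D_0$ at $y$ is not orthogonal to $T_y$. Let $p_i(x,y)\in\mP(T_{x_i}T)$ be the direction of the line of $T_y$ that joins $x_i$ to $x$.

The map $\tau_{x_i}$ identifies $D_0$ with a pencil of lines in $\mP(T_{x_i}T)$. So in suitable affine coordinates $p_i=(a,b_i)$, where $a$ is a coordinate on $D_0$. On each $T_y\cong\mP^2$ with $y\in D_0$, the function $b_i$ is the projection from $x_i$. Hence $(a,b_1,b_2)$ identifies $T'$ birationally with $\mP^3$.

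Take $w=(x,y)\in T'$ and $y'\in\ov T_x$. Let $Y$ be the component of $\rho^{-1}(T_{y'})$ through $w$. The fibre of $p_1$ through $w$ maps to a line $\Lambda_1$ transversal to $T_{y'}$, so $p_1|_Y$ is \'etale at $w$.

Let $\Lambda$ be a line of $T_{y'}$ through $x$, and let $T_{y''}$ contain $\Lambda$ and $\Lambda_1$. The lines through $x_1$ with direction in $\tau_{x_1}(y'')$ lie on $T_{y''}$. So near $w$ the surface $\rho^{-1}(T_{y''})$ is the inverse image of a line under $p_1$. In particular $p_1$ maps the lift of $\Lambda$ into a line.

By Lemma \ref{lem:linear}, $p_1|_Y$ is projectively equivalent to $\tau_{y'}\circ\rho$, and the same holds for $p_2|_Y$. So $(a,b_1)$ and $(a,b_2)$ differ on $Y$ by a projectivity. This means that $b_2$ is an affine function of $a$ and $b_1$ on $Y$, so $Y$ is a plane in $\mP^3$. These planes depend on three parameters, and Proposition \ref{prop:quotient} applies.
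\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\X$ be the curve of $F$. If $r=2$, then $F\cong H_q$. In case (A) we are done by Proposition \ref{prop:hermitian}. So assume (B).

(i) If $r=3$, then $F\cong GK_n$ by Proposition \ref{prop:space}. If $r\geq4$, then by Proposition \ref{prop:threefold} $\X$ is a Galois quotient of a maximal curve $\X'\subset\mP^3$, whose genus is at least $g$. By Propositions \ref{prop:dichotomy}, \ref{prop:hermitian} and \ref{prop:space}, $\X'$ is the curve of $GK_n$ or a Galois quotient of the Hermitian curve. In the first case we are done. In the second, the Hermitian curve covers $\X$ separably with degree at most $q^2/(2g-2)\leq q/3$. This cover is Galois by Theorem \ref{thm:MW}(iii).

(ii) Here $d<p$, since $d^2\ll q$. By Lemma \ref{lem:residual}(iii), $\varepsilon_{r-1}\leq d$, so the $p$-adic criterion of \cite{SV} gives $\varepsilon_i=i$ for $i<r$. Then \eqref{eq:SV} gives $r^2\gtrsim d$. On the other hand, (G1) for a hyperplane section of $S$, together with (B), gives $r\lesssim d^2/\kappa\lesssim d^3/q$. Hence $q^2\lesssim d^5$, and so $g\lesssim q^2/d\lesssim q^{8/5}$. For large $C$ this excludes (B).
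\end{proof}

\end{document}
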